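\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Global Solutions of the Einstein--Euler Equations]{Global Entropy Solutions of the Spherically Symmetric Einstein--Euler Equations with Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spherically symmetric Einstein--Euler equations with the pressure law $p=k^2\mu$, $0<k<1$, have an entropy solution for all Schwarzschild time, for arbitrary initial data of finite mass with $\sup 2m/r<1$. The data may be large and unbounded and may contain vacuum. The total mass is conserved, and both the Euler equations and the entropy inequality hold up to the centre. The same result holds for the relativistic Euler equations on Minkowski space in every dimension $n\geq2$. The proof starts from a flux estimate that is uniform up to the origin, modelled on Schrecker's estimate for isentropic gas dynamics, and combines it with a compactness argument that needs no bound on the density or the Lorentz factor.
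\end{abstract}

\maketitle

\section{Introduction and Main Result}

The spherically symmetric perfect fluid has been a basic model of gravitational collapse since the work of Oppenheimer and Snyder \cite{OS}. Smooth solutions do not last. Shocks form, and the density may blow up at the centre, even at a naked singularity, as found by Ori--Piran \cite{OP} and proved by Guo--Had\v zi\'c--Jang \cite{GHJ}. A global theory for large data must therefore be a theory of weak solutions with a possibly singular centre. For the scalar field, such a theory was given by Christodoulou \cite{Chr86}. For a fluid with a linear pressure law and sound speed below that of light, the corresponding existence problem has, to our knowledge, remained open, even when gravity is neglected. We solve it here.

The Einstein--Euler equations are
\begin{equation}\label{eq:EE}
\mathrm{Ric}_{\alpha\beta}-\tfrac12Rg_{\alpha\beta}=8\pi T_{\alpha\beta},\qquad \nabla_\alpha T^{\alpha\beta}=0,\qquad T^{\alpha\beta}=(\mu+p)\mathbf u^\alpha\mathbf u^\beta+pg^{\alpha\beta},
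\end{equation}
where $\mu\geq0$ is the energy density and $\mathbf u$ the unit timelike velocity. We take $p=k^2\mu$ with $k\in(0,1)$; the radiation fluid is $k^2=1/3$. In Schwarzschild coordinates, a spherically symmetric metric reads
$$g=-h^2D\,dt^2+D^{-1}dr^2+r^2d\Omega^2,$$
where $t$ is proper time at infinity. We treat two cases at once, by means of a parameter $\ka$:
\begin{itemize}
\item $\ka=1$, $n=3$: the system \eqref{eq:EE};
\item $\ka=0$, $n\geq2$: the equations $\nabla_\alpha T^{\alpha\beta}=0$ on Minkowski space $\R^{1+n}$, where $h=D=1$.
\end{itemize}

Write $\R_+=(0,\infty)$. Let $\tanh u$ be the radial speed of the fluid measured by observers at fixed $r$, and set $\rho=|\mathbb S^{n-1}|r^{n-1}\mu$. The energy, momentum and radial stress per unit radius are
$$E=\rho(\cosh^2u+k^2\sinh^2u),\quad S=(1+k^2)\rho\sinh u\cosh u,\quad P=\rho(\sinh^2u+k^2\cosh^2u).$$
They satisfy $\rho\leq E$ and
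\begin{equation}\label{eq:algebra}
E-P=(1-k^2)\rho,\quad EP-S^2=k^2\rho^2,\quad k^2E\leq P\leq E,\quad \tfrac14\rho e^{2|u|}\leq E\leq\rho e^{2|u|}.
\end{equation}
The map $(\rho,u)\mapsto U=(E,S)$ is a diffeomorphism from $\R_+\times\R$ onto the cone $K=\{E>|S|\}$. The functions $\rho$ and $F(U)=(S,P)$ extend continuously to $\overline K$, with $\rho=0$ on $\partial K$. The vertex $U=0$ is the vacuum. The other points of $\partial K$ describe null dust, which is not a state of the fluid.

Two of the Einstein equations determine the metric from $U$:
\begin{equation}\label{eq:metric}
m=\int_0^rE\,dy,\qquad D=1-\frac{2\ka m}{r},\qquad h=\exp\Big(-\ka\int_r^\infty\frac{2E-(1-k^2)\rho}{yD}\,dy\Big).
\end{equation}
With $c=hD$, the Euler equations become (\textit{cf.}~\cite{GT,NC})
\begin{equation}\label{eq:Euler}
\begin{cases}E_t+(cS)_r=0,\\ S_t+(cP)_r=f\rho,\end{cases}
\qquad f=\frac hr\Big((n-1)k^2D-\ka(1-k^2)\frac mr-2\ka k^2\rho\Big).
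\end{equation}
For $\ka=1$, the two remaining Einstein equations are (see the Appendix)
\begin{equation}\label{eq:remaining}
m_t=-cS,\qquad \Big(\frac{S}{rD}\Big)_t+\Big(\frac{hP}{r}+\frac{hm}{r^2}\Big)_r+\frac{c_r}{r}=\frac{2k^2h\rho}{r^2}.
\end{equation}
We prescribe $U|_{t=0}=U_0=(E_0,S_0)$ and write $D_0$ for the corresponding function $D$.

\begin{definition}\label{def:solution}
A function $U\in L^\infty(\R_+;L^1(\R_+))$ with values in $K\cup\{0\}$ is a \textit{global finite-energy entropy solution} with data $U_0$ if the following hold.
\begin{itemize}
\item[(i)] For all $T,\la>0$, the functions $D$ and $h$ have positive lower bounds on $(0,T)\times(\la,\infty)$. Moreover, $f\rho\in L^1((0,T)\times\R_+)$ and $(1+E)/D\in L^1((0,T)\times(0,1))$.
\item[(ii)] For all $\varphi\in C_c^\infty([0,\infty)^2)$,
\begin{equation}\label{eq:weakE}
\iint(E\varphi_t+cS\varphi_r)\,dr\,dt+\int E_0\varphi(0,r)\,dr=0,
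\end{equation}
and, if in addition $\varphi(t,0)=0$ for all $t$,
\begin{equation}\label{eq:weakS}
\iint(S\varphi_t+cP\varphi_r+f\rho\varphi)\,dr\,dt+\int S_0\varphi(0,r)\,dr=0.
\end{equation}
\item[(iii)] If $\ka=1$, then \eqref{eq:remaining} holds in the sense of distributions on $\R_+^2$.
\item[(iv)] The inequality $\nabla_\alpha(\mu^{1/(1+k^2)}\mathbf u^\alpha)\geq0$ holds in the following sense. With $\mathcal S=r^{n-1}D^{-1/2}\mu^{1/(1+k^2)}$, for all $0\leq\varphi\in C_c^\infty([0,\infty)^2)$,
\begin{equation}\label{eq:secondlaw}
\iint\mathcal S\,(\varphi_t\cosh u+c\varphi_r\sinh u)\,dr\,dt+\int(\mathcal S\varphi\cosh u)\big|_{t=0}\,dr\leq0,
\end{equation}
where the last integral is evaluated on the data.
\end{itemize}
\end{definition}

No condition is placed on $\varphi_r(t,0)$. For $\ka=0$, (ii) is therefore equivalent to the weak formulation on all of $\R^n$; see the Appendix. Our main result is the following.

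\begin{theorem}\label{thm:main}
Let $k\in(0,1)$, and let either $\ka=1$, $n=3$ or $\ka=0$, $n\geq2$. Let $U_0:\R_+\to K\cup\{0\}$ be measurable, with
$$M:=\int_0^\infty E_0\,dr<\infty,\qquad d_0:=\tfrac12\inf_{r>0}D_0(r)>0.$$
Then there is a global finite-energy entropy solution with data $U_0$. For almost every $t>0$ and all $r>0$,
$$\int_0^\infty E(t,y)\,dy=M,\qquad D(t,r)\geq e^{-1/d_0-t/r}.$$
Moreover, for all $T>0$,
$$\esssup_{r>0}\int_0^TcE\,dt+\int_0^T\!\!\int_0^\infty h\rho(1+\ka\rho)\,\frac{dr}{r}\,dt\leq C(k,n)(1+M+\ka T).$$
\end{theorem}

The condition $d_0>0$ is automatic for $\ka=0$. For $\ka=1$ it says that the initial spheres are uniformly untrapped. The solution is global in Schwarzschild time. We make no claim about uniqueness or geodesic completeness, and the metric may degenerate as $r\to0$.

For the Einstein--Euler equations in spherical symmetry, Groah--Temple \cite{GT} constructed solutions of bounded variation, locally in time and away from the centre. Burtscher--LeFloch \cite{BL} obtained semi-global solutions of bounded variation for a class of data that form trapped surfaces. Christodoulou \cite{Chr95} studied a two-phase model with sound speeds $0$ and $1$. Global foliations by weak solutions have been studied in Gowdy and $\mathbb T^2$ symmetry, where there is no centre, by LeFloch--Rendall \cite{LR} and in the finite-energy programme of Le Floch--LeFloch \cite{LL1,LL2,LL3}.

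On Minkowski space, planar flows with large data were treated by Smoller--Temple \cite{ST} in $BV$, and by LeFloch--Yamazaki \cite{LY} and Chen--Schrecker \cite{CS} in $L^\infty$. Mizohata \cite{Miz} considered radial flows outside a ball. For numerical evidence of pressure blow-up when shocks reflect at the origin, see Kunik--Liu--Warnecke \cite{KLW}.

Our starting point is an idea of Schrecker \cite{Sch} for the non-relativistic isentropic equations, which builds on \cite{LPT,LW,CP}. One takes an entropy that is odd in the velocity and has a coercive flux, and integrates its balance law over the exterior of a sphere. The singular geometric source has a favourable sign. The resulting estimate is uniform up to the origin and prevents a boundary layer from forming there. In our setting the momentum $S$ serves as this entropy, since its flux $P$ dominates the whole energy.

We use the following approximation. Let $I_j=(1/(2j),2j)$. Choose $\zeta_j\in C_c^\infty(\R;[0,1])$ with $\{\zeta_j>0\}=I_j$ and $\zeta_j=1$ on $[1/j,j]$, and put $[\rho]_j=\min\{\rho,j\}$. We solve
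\begin{equation}\label{eq:approx}
U_t+(\zeta_jcF(U))_r=(0,\zeta_jf\rho)\quad\text{on }(0,j)\times\R_+,\qquad U|_{t=0}=U_0^j.
\end{equation}
Here $m$, $D$ and $c=hD$ are defined as before, but \textit{$\rho$ is replaced by $[\rho]_j$ in the formulae for $h$ and $f$}. Consequently,
\begin{equation}\label{eq:cr}
h_r\geq\ka\,\frac{h(E+P)}{rD},\qquad c_r=\ka\,\frac hr\Big(\frac{2m}{r}-(1-k^2)[\rho]_j\Big).
\end{equation}
The data $U_0^j$ vanish outside $I_j$. On $I_j$, regarded as a circle, they are smooth, take values in $K$, and satisfy $\|U_0^j-U_0\|_{L^1(I_j)}\leq d_0/(4j)$. Such data are obtained by mollifying and adding a small constant to $E_0$. Then $D_0^j\geq d_0$, $U_0^j\to U_0$ in $L^1(\R_+)$, and $M_j:=\int E_0^j\,dr\leq M+1$.

\begin{proposition}\label{prop:approx}
Problem \eqref{eq:approx} has a weak solution $U^j$ with values in $K\cup\{0\}$, which vanishes outside $I_j$ and lies in $L^\infty(0,j;L^p(\R_+))$ for all $p<\infty$. It satisfies $\int E\,dr=M_j$, $m_t=-\zeta_jcS$, and the entropy inequalities \eqref{eq:entropyineq} below. For almost every $t\in(0,j)$ and all $r>0$, we have $0<c\leq h\leq1$ and
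\begin{gather}
\frac1D\leq e^{1/d_0+t/r},\qquad \log\frac1h\leq\frac{2(M+1)}{r}e^{1/d_0+t/r},\qquad\int_0^r\frac{dy}{D}\leq\frac r{d_0}+t,\label{eq:metricbounds}\\
\ka\int_0^\infty\frac{hE}{yD}\,dy\leq1.\label{eq:lapse}
\end{gather}
\end{proposition}

The estimate up to the origin is as follows.

\begin{lemma}\label{lemma:origin}
For $T\leq j$, the solution $U^j$ satisfies
$$\esssup_{r>0}\int_0^T\zeta_jcE\,dt+\int_0^T\!\!\int_0^\infty\zeta_j\Big(\frac{h\rho(1+\ka[\rho]_j)}{r}+|f|\rho\Big)\,dr\,dt\leq C(k,n)(1+M+\ka T).$$
\end{lemma}

In contrast to \cite{Sch}, the flux here grows no faster than the energy. The lemma alone therefore does not prevent the energy from concentrating, or from turning into null dust, as $j\to\infty$. We exclude both by approximating the energy with concave entropies, using the estimates at the origin to show that nothing is lost there.

The paper is organised as follows. In \S\ref{sec:integrability} we prove Lemma \ref{lemma:origin} and deduce higher integrability. In \S\ref{sec:noloss} we show that no energy is lost in the limit. The compactness tools are in \S\ref{sec:compactness}. Proposition \ref{prop:approx} is proved in \S\ref{sec:viscous}, using only \S\ref{sec:compactness} and the algebraic identities of \S\ref{sec:integrability}. Theorem \ref{thm:main} is proved in \S\ref{sec:proof}.

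\section{Uniform integrability estimates}\label{sec:integrability}

We omit the superscript $j$ where no confusion can arise. The system $U_t+F(U)_r=0$ is invariant under boosts and under scaling of $\rho$, so it has entropies in separated form. They are the relativistic counterparts of those used by Huang--Wang \cite{HW} for isothermal gases; see also \cite{LY,LL4} for relativistic entropies. For $\xi\neq\pm k$, put
$$A=A(\xi)=\frac{k^2(1-\xi^2)}{(1+k^2)(k^2-\xi^2)},\qquad b=b(\xi)=\frac{(1-k^2)\xi}{k^2-\xi^2},\qquad\Phi_\xi=\rho^Ae^{bu},$$
and
$$\eta_\xi=\Phi_\xi(\cosh u+\xi\sinh u),\qquad q_\xi=\Phi_\xi(\sinh u+\xi\cosh u),\qquad Z_\xi^\pm=\tfrac12(k^2\mp\xi)\Phi_\xi e^{\pm u}.$$
Except in the proof of Lemma \ref{lemma:reduction}, $\xi$ is real and $|\xi|<k$, so that $|q_\xi|\leq\eta_\xi$. The function $b$ is odd and increasing on $(-k,k)$, and
\begin{equation}\label{eq:exponents}
\begin{gathered}
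(1+k^2)A=1+\xi b,\qquad 1-b=\frac{(k^2-\xi)(1+\xi)}{k^2-\xi^2},\\
1-A=\frac{k^4-\xi^2}{(1+k^2)(k^2-\xi^2)},\qquad 2A-1-b=\frac{(1-k^2)(k^2-\xi)(1-\xi)}{(1+k^2)(k^2-\xi^2)}.
\end{gathered}
\end{equation}
With $a=(1+k^2)A\geq1$ we have $(a-1)(a-k^2)=k^2b^2$, so $A$ is a strictly convex function of $b$.

At $\xi=\pm k^2$ we recover the conserved quantities: $(\eta_\xi,q_\xi)=(E\pm S,S\pm P)$. Also $Z^-_{k^2}=k^2\rho$ and $Z^+_{k^2}=0$. For $|\xi|\leq k^2$ we have $Z_\xi^\pm\geq0$ and $(1+|b|)/2\leq A\leq1$, whence
\begin{equation}\label{eq:growth}
\eta_\xi+Z_\xi^++Z_\xi^-\leq C\rho^Ae^{(1+|b|)|u|}\leq CE^A\leq C(1+E),
\end{equation}
uniformly in $\xi$. For $|\xi|<k^2$ both inequalities on $A$ are strict. In that range $\eta_\xi$, $q_\xi$ and $Z_\xi^\pm$ grow sublinearly and extend continuously by zero to $\partial K$.

Let $\ell=(1+k^2)^{-1}\log\rho$. We verify in the Appendix that $(\eta_\xi,q_\xi)$ is an entropy pair, and that
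\begin{gather}
\nabla\eta_\xi\cdot F=Aq_\xi,\qquad\rho\,\partial_S\eta_\xi=Ak^{-2}(Z_\xi^--Z_\xi^+),\label{eq:gradient}\\
\eta_\xi P-q_\xi S=\rho(Z_\xi^-+Z_\xi^+),\qquad q_\xi E-\eta_\xi S=\rho(Z_\xi^--Z_\xi^+),\label{eq:wedge}\\
\nabla^2\eta_\xi(U_r,U_r)=A(A-1)\frac{(1+k^2)^2}{2k^2}\,\Phi_\xi\sum_\pm\Big(1\pm\frac\xi k\Big)(\cosh u\pm k\sinh u)(k\ell_r\pm u_r)^2.\label{eq:hessian}
\end{gather}
Thus $\eta_\xi$ is concave for $|\xi|<k^2$ and convex for $k^2<|\xi|<k$.

The entropy inequalities in Proposition \ref{prop:approx} are
\begin{equation}\label{eq:entropyineq}
\iint(\eta_\xi\varphi_t+cq_\xi\varphi_r+\Sigma_\xi\varphi)\,dr\,dt+\int\eta_\xi(U_0^j)\varphi(0,r)\,dr\leq0
\end{equation}
for $|\xi|\leq k^2$ and $0\leq\varphi\in C_c^\infty([0,j)\times(1/j,j))$, with equality if $|\xi|=k^2$. The source is
$$\Sigma_\xi=(1-A)c_rq_\xi+Ak^{-2}f(Z_\xi^--Z_\xi^+).$$
For fixed $j$ the functions $\eta_\xi,q_\xi,\Sigma_\xi$ are locally in $L^2$, so compactly supported $W^{1,2}$ test functions are also allowed. By \eqref{eq:cr} and \eqref{eq:cancel},
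\begin{equation}\label{eq:source}
\Sigma_\xi=\ka\frac hr[\rho]_j\big((1-b)Z_\xi^+-(1+b)Z_\xi^-\big)+2\ka(1-A)\frac{hm}{r^2}q_\xi+Ak^{-2}f_*(Z_\xi^--Z_\xi^+),
\end{equation}
where $f_*=\frac hr\big((n-1)k^2D-\ka(1-k^2)\frac mr\big)$. Since $\ka m/r<\frac12$, we have $|f_*|\leq Ch/r$.

\begin{proof}[Proof of Lemma \ref{lemma:origin}]
Define
$$\psi=\int_r^\infty S\,dy,\qquad G=\int_r^\infty\zeta_jf\rho\,dy.$$
Then $|\psi|\leq M+1$, and the momentum equation gives
\begin{equation}\label{eq:psi}
\psi_r=-S,\qquad\psi_t=\zeta_jcP+G.
\end{equation}
Hence, for almost every $r>0$,
\begin{equation}\label{eq:exterior}
\Big|\int_0^T\zeta_jcP(t,r)\,dt+\int_0^T\!\!\int_r^\infty\zeta_jf\rho\,dy\,dt\Big|\leq2(M+1).
\end{equation}
If $\ka=0$, then $f=(n-1)k^2/r$. Both terms in \eqref{eq:exterior} are non-negative, and the lemma follows from $P\geq k^2E$.

If $\ka=1$, then $f\leq2k^2h(1-[\rho]_j)/r$, and $\int_0^T\!\int h\rho\,r^{-1}dr\,dt\leq T$ by \eqref{eq:lapse}. For $r<1/(2j)$ the first term of \eqref{eq:exterior} vanishes, so
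$$2k^2\int_0^T\!\!\int_0^\infty\zeta_jh\rho[\rho]_j\,\frac{dr}r\,dt\leq2(M+1)+2k^2T.$$
As $|f|\leq Ch(1+[\rho]_j)/r$, this bounds $\zeta_jf\rho$ in $L^1$. Returning to \eqref{eq:exterior} for general $r$ gives the flux bound.
\end{proof}

Next we use the potential $\psi$ as a multiplier. This is a form of the interaction estimates of Tartar and Bony; see \cite{Bony,Serre}.

\begin{lemma}\label{lemma:interaction}
Let $\mathcal Q\subset[0,\infty)\times\R_+$ be compact. There is a constant $C_{\mathcal Q}$ such that, for all large $j$ and all $|\xi|\leq k^2$,
\begin{equation}\label{eq:interaction}
\iint_{\mathcal Q}\big(\rho^2+\rho Z_\xi^++\rho Z_\xi^-\big)\,dr\,dt\leq C_{\mathcal Q}.
\end{equation}
For each fixed $|\xi|<k^2$, the sequences $(\rho Z_\xi^\pm)(U^j)$ are equi-integrable on $\mathcal Q$.
\end{lemma}

\begin{proof}
Take $0\leq\chi\in C_c^\infty([0,T)\times\R_+)$ equal to $1$ on $\mathcal Q$, and write $Z=Z_\xi^++Z_\xi^-$. By \eqref{eq:metricbounds}, \eqref{eq:growth} and \eqref{eq:source}, there are constants $c_1,C_1>0$, independent of $j$ and $\xi$, such that
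$$c\geq c_1,\qquad|\Sigma_\xi|\leq C_1(\rho Z+1+E)\qquad\text{on }\supp\chi.$$
By \eqref{eq:psi} and \eqref{eq:wedge}, $\eta_\xi\psi_t+cq_\xi\psi_r=c\rho Z+G\eta_\xi$ on $\supp\chi$. We test \eqref{eq:entropyineq} with $\chi e^{\Lambda\psi}$, where $\Lambda=(C_1+1)/c_1$, and drop the non-negative initial term. This gives
$$\iint\chi e^{\Lambda\psi}\rho Z\leq\iint e^{\Lambda\psi}\big(\Lambda\chi|G|\eta_\xi+(|\chi_t|+|\chi_r|)\eta_\xi+C_1\chi(1+E)\big).$$
Here $\psi$ is bounded, $\int\chi\eta_\xi\,dr$ is bounded uniformly in $t$, and $\int_0^T\sup_r|G|\,dt$ is bounded by Lemma \ref{lemma:origin}. So $\iint_{\mathcal Q}\rho Z\leq C$. The choice $\xi=k^2$ gives the bound on $\rho^2$.

Now fix $|\xi|<k^2$. Up to a constant factor, $\rho Z_\xi^\pm$ equals $\rho^{1+A}e^{(b\pm1)u}$. Choose distinct $\xi_1,\xi_2\in(-k^2,k^2)$ with $b(\xi_1)+b(\xi_2)=2b$. By strict convexity, $A_*=\frac12(A(\xi_1)+A(\xi_2))>A$. By \eqref{eq:interaction} and the Cauchy--Schwarz inequality, $\rho^{1+A_*}e^{(b\pm1)u}$ is bounded in $L^1(\mathcal Q)$. The integral of $\rho Z_\xi^\pm$ over $\mathcal Q\cap\{\rho>L\}$ is therefore at most $CL^{A-A_*}$. On $\{\rho\leq L\}$ we have $\rho Z_\xi^\pm\leq C_LE^{(1+|b|)/2}$, which is equi-integrable because $|b|<1$.
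\end{proof}

\section{Conservation of energy in the limit}\label{sec:noloss}

After passing to a subsequence, $(U^j,c^j)$ generates a Young measure $\nu_{t,r}$, a family of probability measures on $\overline K\times(0,1]$. We denote integration against it by $\av{\cdot}$. Recall \cite{Ball} that if $\beta$ is continuous and $\beta(U^j,c^j)$ is locally equi-integrable, then $\beta(U^j,c^j)\rightharpoonup\av\beta$ in $L^1_{loc}$. If $\beta\geq0$ is lower semicontinuous, then $\iint\av\beta\leq\liminf\iint\beta(U^j,c^j)$.

\begin{lemma}\label{lemma:noloss}
For every $T>0$,
$$\int_0^T\!\!\int_0^\infty\av{E\mathbf 1_K}\,dr\,dt=\int_0^T\!\!\int_0^\infty\av E\,dr\,dt=MT.$$
In particular, for almost every $(t,r)$, we have $U\in K\cup\{0\}$ $\nu_{t,r}$-almost everywhere.
\end{lemma}

We show that the energy carried by fluid states cannot decrease. A similar principle is used for the homogeneous Boltzmann equation in \cite{MW}.

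\begin{proof}
Lower semicontinuity gives $\int_0^T\!\int\av E\leq MT$, so it suffices to bound the first integral from below. Let $\xi=k^2-\de$ with $\de>0$ small, and let $\tilde\eta,\tilde q,\tilde\Sigma$ be the averages of $\eta,q,\Sigma$ over the two parameters $\pm\xi$. By \eqref{eq:exponents}, $1-A$ and $1-b$ are comparable to $\de$. Moreover,
\begin{equation}\label{eq:tildelimit}
0\leq\tilde\eta\leq C(1+E),\qquad\tilde\eta\to E\mathbf 1_K\quad\text{pointwise on $\overline K$ as }\de\to0.
\end{equation}
We will use the elementary inequalities
\begin{equation}\label{eq:sinh}
|\sinh((1-b)u)|\leq C\de e^{|u|/2}\leq C\big(\de^{1/2}+\de^{3/2}e^{|u|}\big).
\end{equation}

Test \eqref{eq:entropyineq} with $(T-t)_+\chi(r)$, where $0\leq\chi\in C_c^\infty(\R_+)$. Since $\tilde\eta$ is continuous and sublinear, letting $j\to\infty$ gives
\begin{equation}\label{eq:lower}
\int_0^T\!\!\int\av{\tilde\eta}\chi\,dr\,dt\geq T\int\tilde\eta(U_0)\chi\,dr-T\mathcal R,\qquad\mathcal R=\limsup_{j\to\infty}\int_0^T\!\!\int\big|c\tilde q\chi'+\tilde\Sigma\chi\big|\,dr\,dt.
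\end{equation}

\textit{The case $\ka=1$.} We have
$$Z_\xi^+=\tfrac\de2\rho^Ae^{(1+b)u},\qquad Z_{-\xi}^-=\tfrac\de2\rho^Ae^{-(1+b)u},\qquad Z_{-\xi}^+-Z_\xi^-=(k^2+\xi)\rho^A\sinh((1-b)u).$$
In $\Sigma_\xi+\Sigma_{-\xi}$, the coefficient of $h[\rho]_j/r$ in \eqref{eq:source} is
$$(1-b)(Z_\xi^+-Z_{-\xi}^-)+(1+b)(Z_{-\xi}^+-Z_\xi^-).$$
The other terms add up to $O(\de)(1+E)$ on $\supp\chi$. By \eqref{eq:sinh}, it follows that
$$|\tilde\Sigma|\leq C_\chi\de^{1/2}\big(1+E+\rho^2+\rho Z_\xi^++\rho Z_{-\xi}^-\big)\qquad\text{on }\supp\chi.$$
Lemma \ref{lemma:interaction} then gives $\int_0^T\!\int|\tilde\Sigma|\chi\leq C_{\chi,T}\,\de^{1/2}$.

Choose $\chi(r)=\chi_*(\la\log r)$, where $\chi_*\in C_c^\infty(\R;[0,1])$ and $\chi_*(0)=1$. Then $|\chi'|\leq C\la/r$. By \eqref{eq:growth}, H\"older's inequality and \eqref{eq:lapse},
$$\int|c\tilde q\chi'|\,dr\leq C\la\int_{\supp\chi}(cE)^A\,\frac{dr}r\leq C\la\Big(\int_{\supp\chi}\frac{dr}r\Big)^{1-A}.$$
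Thus $\limsup_{\de\to0}\mathcal R\leq C\la T$. We let $\de\to0$ in \eqref{eq:lower}, using \eqref{eq:tildelimit}, and then let $\la\to0$. This proves the claim.

\textit{The case $\ka=0$.} Now \eqref{eq:lapse} gives no information, and we use Lemma \ref{lemma:origin} instead. We have $c=1$ and $r\Sigma_\xi=(n-1)A\Phi_\xi(\xi\cosh u-k^2\sinh u)$. Put $\sigma=(n-1)A\de/(1+\xi)$. Then $\sigma-(n-1)Ak^2=-\xi(\sigma+(n-1)A)$, so
$$\sigma\tilde q+r\tilde\Sigma=-\xi\big(\sigma+(n-1)A\big)\rho^A\sinh((1-b)u).$$
Let $\theta$ be smooth and non-decreasing, with $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$. For $2\la<1<R$, take
$$\chi=r^\sigma\theta(r/\la)\big(1-\theta(r/R)\big).$$
The derivative of the inner cut-off contributes at most $C\la^\sigma$ to $\mathcal R$, by the flux bound in Lemma \ref{lemma:origin}. That of the outer cut-off contributes at most $CR^{\sigma-A}$, by H\"older's inequality and the mass bound.

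For the remaining part, we use \eqref{eq:sinh}, \eqref{eq:growth} and Young's inequality $r^\sigma\rho^A\leq\rho+r^{\sigma/(1-A)}$. For large $j$, that part is at most
$$C\de^{1/2}\int_0^T\!\!\int_\la^{2R}\big(\rho+r^{\sigma/(1-A)}\big)\frac{dr}r\,dt+C\de^{3/2}\int_\la^{2R}r^{\sigma-1}\int_0^T(1+E)\,dt\,dr.$$
Since $\sigma$ is comparable to both $\de$ and $1-A$, Lemma \ref{lemma:origin} bounds this by $C_R\de^{1/2}$, independently of $\la$. Hence
$$\mathcal R\leq C\la^\sigma+C_R\de^{1/2}+CR^{\sigma-A}.$$
We let $\la\to0$, then $\de\to0$, then $R\to\infty$ in \eqref{eq:lower} to conclude.
\end{proof}

\section{Compactness lemmas}\label{sec:compactness}

Our estimates do not bound the entropy pairs in $L^2$, so the classical div--curl lemma does not apply to $U^j$. The following version uses the causal character of the currents instead. The localisation at Lebesgue points is in the spirit of M\"uller \cite{Mul}.

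\begin{lemma}\label{lemma:divcurl}
Let $O\subset\R^2$ be open and bounded. For $i=1,2$, let $\eta_i^j,q_i^j\in L^2(O)$ satisfy $|q_i^j|\leq\eta_i^j$, and let $\pi_i^j=\partial_t\eta_i^j+\partial_rq_i^j$ be measures of uniformly bounded total variation. Suppose that $\eta_i^j$, $q_i^j$ and $\Delta^j=\eta_1^jq_2^j-\eta_2^jq_1^j$ converge weakly in $L^1(O)$ to $\bar\eta_i$, $\bar q_i$ and $\bar\Delta$. Then $\bar\Delta=\bar\eta_1\bar q_2-\bar\eta_2\bar q_1$ almost everywhere.
\end{lemma}

\begin{proof}
We may assume that $|\pi_1^j|+|\pi_2^j|$ converges weakly-$*$ to a measure $\pi$. Almost every $z_0\in O$ is a Lebesgue point of the five limits and satisfies $\pi(B_\la(z_0))=O(\la^2)$. Fix such a point, and let $\bar\eta_i,\bar q_i,\bar\Delta$ now denote the values there. Fix also $\varphi\in C_c^\infty(\mathcal Q)$ with $\int\varphi=1$, where $\mathcal Q=(-1,1)^2$.

Compose all functions with $z\mapsto z_0+\la z$. The divergences of the rescaled fields have total variation $\la^{-1}|\pi_i^j|(B_{2\la}(z_0))$ on $B_2$, and the upper limit of this as $j\to\infty$ is $O(\la)$. We take a diagonal sequence with $\la\to0$ and mollify each member. As each member is in $L^2$, a sufficiently fine mollification changes $\Delta^j$ arbitrarily little in $L^1(\mathcal Q)$. We obtain smooth fields on $\mathcal Q$, denoted as before, with $|q_i^j|\leq\eta_i^j$ and
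$$(\eta_i^j,q_i^j)\to(\bar\eta_i,\bar q_i)\ \text{in }\mathcal D'(\mathcal Q),\qquad\int\varphi\Delta^j\to\bar\Delta,\qquad\|\pi_i^j\|_{L^1(\mathcal Q)}\to0.$$

Let $g_i^j=\int_0^r\pi_i^j\,dy$, so that $\int\sup_r|g_i^j|\,dt\to0$. There are potentials $\psi_i^j$ with
$$\partial_r\psi_i^j=\eta_i^j,\qquad\partial_t\psi_i^j=-q_i^j+g_i^j.$$
After adding constants, $\psi_i^j\to\bar\psi_i:=\bar\eta_ir-\bar q_it$ in $\mathcal D'(\mathcal Q)$. Integrating along a segment and using $|q_i^j|\leq\eta_i^j$, we find
$$\psi_i^j(t',r')\geq\psi_i^j(t,r)-\|\pi_i^j\|_{L^1(\mathcal Q)}\qquad\text{whenever }r'-r\geq|t'-t|.$$
Up to $o(1)$, the values of $\psi_i^j$ on a small ball therefore lie between smooth averages over two nearby balls, one to the left and one to the right. Since $\bar\psi_i$ is continuous, $\psi_i^j\to\bar\psi_i$ locally uniformly. In particular, $\int|\varphi|\eta_1^j\,dr$ is bounded uniformly in $t$ and $j$.

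We now multiply $\pi_1^j$ by $\varphi(\psi_2^j-\bar\psi_2)$ and integrate by parts. The terms containing the undifferentiated factor $\psi_2^j-\bar\psi_2$ tend to zero. What is left is
$$\int\varphi\big(-\Delta^j+\eta_1^jg_2^j+\eta_1^j\bar q_2-q_1^j\bar\eta_2\big)\to0.$$
The term with $g_2^j$ also tends to zero, and the lemma follows.
\end{proof}

Let $\Pi$ be the interior of the convex hull of $(0,0)$, $(2,0)$ and $(1,\pm2)$. By \eqref{eq:algebra} and Young's inequality,
\begin{equation}\label{eq:Pi}
\rho^xe^{yu}\leq C(1+E+\rho^2)\qquad\text{for }(x,y)\in\overline\Pi.
\end{equation}
We also note that
\begin{equation}\label{eq:commutator}
\eta_{\xi_1}q_{\xi_2}-\eta_{\xi_2}q_{\xi_1}=(\xi_2-\xi_1)\Phi_{\xi_1}\Phi_{\xi_2}.
\end{equation}

The next lemma reduces Young measures with unbounded support. It borrows analytic continuation in the entropy parameter from Huang--Wang \cite{HW}, and the use of an algebraic identity between several commutation relations from Lions--Perthame--Souganidis \cite{LPS}. The coefficient $c$ is kept inside the averages, because its strong convergence is not known in advance.

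\begin{lemma}\label{lemma:reduction}
Let $\nu$ be a probability measure in the variables $(U,c)\in(K\cup\{0\})\times(0,C]$, with $\av{E+\rho^2}<\infty$. Suppose that, for all sufficiently small rational $\xi_1,\xi_2$,
\begin{equation}\label{eq:Tartar}
(\xi_2-\xi_1)\av{c\,\Phi_{\xi_1}\Phi_{\xi_2}}=\av{\eta_{\xi_1}}\av{cq_{\xi_2}}-\av{\eta_{\xi_2}}\av{cq_{\xi_1}}.
\end{equation}
Then $U$ is constant $\nu$-almost everywhere.
\end{lemma}

\begin{proof}
We may assume $\nu(U\in K)>0$. We set $\Phi_\xi=0$ at the vacuum. Let $\Omega$ be the connected component containing $0$ of the open set
$$\{\xi\in\mathbb C\setminus\{\pm k\}:(2\operatorname{Re}A,2\operatorname{Re}b)\in\Pi\}.$$
By \eqref{eq:Pi}, the left side of \eqref{eq:Tartar} defines a holomorphic function $W(\xi_1,\xi_2)$ on $\Omega^2$. Write $W_{il}=W(\xi_i,\xi_l)$. The right side of \eqref{eq:Tartar} is the determinant of two plane vectors. Hence the Pl\"ucker identity
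\begin{equation}\label{eq:Plucker}
W_{12}W_{34}-W_{13}W_{24}+W_{14}W_{23}=0
\end{equation}
holds for small rational $\xi_1,\dots,\xi_4$, and so on all of $\Omega^4$.

If $\xi=iy$ with $|y|\leq k$, then $b$ is imaginary and $\frac12\leq A\leq(1+k^2)^{-1}$. If $\xi=ke^{i\vartheta}\neq\pm k$, then
$$b=i\omega,\qquad\omega=\frac{1-k^2}{2k\sin\vartheta},\qquad\operatorname{Re}A=\tfrac12,\qquad\Phi_\xi=\sqrt\rho\,e^{i\omega(u+k\ell\cos\vartheta)}.$$
So $\Omega$ contains this segment and both arcs. Fix a sign $\pm$. For large $\omega>0$, let $\xi(\omega)$ be the corresponding point of the upper arc near $\pm k$. Then
$$\xi(\omega)=\pm k+\frac{i(1-k^2)}{2\omega}+O(\omega^{-2}),\qquad\omega\cos\vartheta=\pm\omega+O(\omega^{-1}).$$

Given $s\in\R$, take $\xi_1=\xi(\omega)$, $\xi_2=\xi(\omega+s)$, $\xi_3=\overline{\xi_1}$, $\xi_4=\overline{\xi_2}$, and let $\omega\to\infty$. Then $W_{12}$ and $W_{34}$ are $O(\omega^{-2})$. By dominated convergence, after multiplication by $i\omega/(1-k^2)$, the quantities $W_{13}$, $W_{24}$, $W_{14}$, $W_{23}$ tend respectively to
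$$\av{c\rho},\qquad\av{c\rho},\qquad\av{c\rho\,e^{-is(u\pm k\ell)}},\qquad\av{c\rho\,e^{is(u\pm k\ell)}}.$$
Multiplying \eqref{eq:Plucker} by $\omega^2$, we obtain
$$\big|\av{c\rho\,e^{is(u\pm k\ell)}}\big|=\av{c\rho}\qquad\text{for all }s\in\R.$$
A probability measure on $\R$ whose Fourier transform has modulus one everywhere is a point mass. Hence both $u+k\ell$ and $u-k\ell$ are constant almost everywhere on $\{U\in K\}$, and $U$ takes a single value $U_*$ there.

Let $\alpha=\nu(U=U_*)>0$. By \eqref{eq:commutator}, the right side of \eqref{eq:Tartar} is now $\alpha$ times the left side. The left side is non-zero for $\xi_1\neq\xi_2$, so $\alpha=1$.
\end{proof}

\section{Viscous approximation}\label{sec:viscous}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
In this proof $j$ is fixed, and constants may depend on it.

\textit{Step 1: the viscous problem.} Put $d_j=\frac12\exp(-1/d_0-2j^2)$. Given $U$ on $I_j$, extended by zero, define $m$ and $D$ by \eqref{eq:metric}, and set
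$$\hat D=\max\{D,d_j\},\qquad c=\exp\Big(-\ka\int_r^\infty\frac{2m/y-(1-k^2)[\rho]_j}{y\hat D}\,dy\Big),\qquad h=\frac c{\hat D}.$$
Define $f$ as in \eqref{eq:Euler}, with $\hat D$ and $[\rho]_j$ in place of $D$ and $\rho$. On $I_j$, regarded as a circle, consider
\begin{equation}\label{eq:viscous}
U_t+(\zeta_jcF(U))_r=(0,\zeta_jf\rho)+\eps U_{rr},\qquad U|_{t=0}=U_0^j.
\end{equation}
The coefficients are periodic, since $\zeta_j$ vanishes to infinite order at the end-points. The maps $U\mapsto\zeta_jcF(U)$ and $U\mapsto\zeta_jf\rho$ are locally Lipschitz in the supremum norm on continuous $K$-valued functions. Duhamel's formula and Schauder estimates give a local classical solution, which continues as long as $U$ stays in a compact subset of $K$.

Since $\int E\,dr=M_j$, the functions $c$, $1/c$, $c_r$ and $f$ are bounded on $I_j$, independently of $t$ and $\eps$. Moreover $|S\pm P|\leq E\pm S$ and $\rho\leq C(E\pm S)$. So each of $w=E\pm S$ solves a linear equation
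$$w_t+(vw)_r=\gamma w+\eps w_{rr}$$
with $v,\gamma$ bounded. By Aronson's theorem \cite{Aro}, the fundamental solution of such an equation has upper and lower Gaussian bounds, with constants depending only on $\eps$, the time interval and the bounds on $v,\gamma$. Thus $E\pm S$ stay between positive constants, and the solution $U^\eps$ exists on $[0,j]$.

\textit{Step 2: estimates independent of $\eps$.} For $|\xi|<k$, \eqref{eq:gradient} gives
\begin{equation}\label{eq:viscousentropy}
\begin{aligned}
\partial_t\eta_\xi+\partial_r(\zeta_jcq_\xi)={}&(1-A)(\zeta_jc)_rq_\xi+Ak^{-2}\zeta_jf(Z_\xi^--Z_\xi^+)\\
&+\eps\partial_r^2\eta_\xi-\eps\nabla^2\eta_\xi(U_r,U_r).
\end{aligned}
\end{equation}
The first line on the right is bounded by $C_\xi\eta_\xi$ in absolute value. For $k^2<\xi<k$, convexity and Gronwall's inequality bound $\int(\eta_\xi+\eta_{-\xi})\,dr$. In this range,
$$\eta_\xi+\eta_{-\xi}\geq C_\xi^{-1}E^Ae^{(1+b-2A)|u|},\qquad 1+b-2A>0,$$
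and $A\to\infty$ as $\xi\to k$. Hence $U^\eps$ is bounded in $L^\infty(0,j;L^p)$ for every $p<\infty$. The lower bound also tends to infinity at each point of $\partial K\setminus\{0\}$, so no Young measure of $(U^\eps,c^\eps)$ charges that set.

For $|\xi|<k^2$, integrating \eqref{eq:viscousentropy} and using concavity bounds $\eps\nabla^2\eta_\xi(U_r,U_r)$ in $L^1$. By \eqref{eq:hessian},
$$|\partial_r\eta_\xi|^2\leq C_\xi\,\eta_\xi\,|\nabla^2\eta_\xi(U_r,U_r)|,$$
so $\eps\partial_r\eta_\xi\to0$ in $L^{3/2}$.

\textit{Step 3: the limit $\eps\to0$.} For $|\xi|<k^2$, the left side of \eqref{eq:viscousentropy} is thus precompact in $W^{-1,3/2}_{loc}$ and bounded in $W^{-1,4}_{loc}$. By interpolation it is precompact in $H^{-1}_{loc}$. The div--curl lemma \cite{Murat,Tartar} states that the determinant of two plane fields passes to the limit if the fields converge weakly in $L^2$ and their divergences are precompact in $H^{-1}_{loc}$. Applying it and dividing by $\zeta_j>0$, we obtain \eqref{eq:Tartar} almost everywhere in $(0,j)\times I_j$.

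By Lemma \ref{lemma:reduction}, a subsequence of $U^\eps$ converges almost everywhere, and in every $L^p$ with $p<\infty$, to a limit $U^j$ with values in $K\cup\{0\}$. Along a further subsequence, $c^\eps$, $c_r^\eps$ and $f^\eps$ converge boundedly almost everywhere to the coefficients determined by $U^j$. We can therefore pass to the limit in \eqref{eq:viscous}, and in \eqref{eq:viscousentropy} to get \eqref{eq:entropyineq}. Because $\zeta_j\leq C\operatorname{dist}(r,\partial I_j)$, cutting off near $\partial I_j$ shows that the extension of $U^j$ by zero solves the equations on $\R_+$. In particular $m_t=-\zeta_jcS$. So $m\in W^{1,p}_{loc}$ for all $p<\infty$, and $m$ is continuous up to $t=0$.

\textit{Step 4: the metric.} There is nothing more to prove if $\ka=0$, so let $\ka=1$. We exploit the monotonicity of $h$, as is done for the Einstein--Vlasov system in \cite{RRS,And}. Let $[0,t_*)\subset[0,j)$ be the maximal interval on which $\inf_rD>d_j$. It is non-empty since $D_0^j\geq d_0>d_j$. On this interval $\hat D=D$, and
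$$(\log h)_r=(\log c)_r-\frac{D_r}{D}=\frac{2E-(1-k^2)[\rho]_j}{rD},\qquad h(t,\infty)=1.$$
So the coefficients are those of \eqref{eq:approx}, and \eqref{eq:cr} holds. As $0<h\leq1$, integrating \eqref{eq:cr} gives \eqref{eq:lapse}. Since $2|S|\leq E+P$, we also have
$$|\partial_tD^{-1}|=\frac{2\zeta_jh|S|}{rD}\leq h_r.$$
Hence $\int_JD^{-1}\,dy\leq|J|/d_0+t$ for every interval $J\subset\R_+$.

Since $m$ is non-decreasing in $r$, we have $yD(t,y)\leq rD(t,r)+y-r$ for $y\geq r$. Therefore
$$\frac r{d_0}+t\geq\int_r^{2r}\frac{r\,dy}{rD(t,r)+y-r}=r\log\Big(1+\frac1{D(t,r)}\Big).$$
This is the first bound in \eqref{eq:metricbounds}, and the second follows from the formula for $h$. Finally, $D=1$ for $r\leq1/(2j)$, so $D\geq2d_j$ everywhere on $[0,t_*)$. By continuity, $t_*=j$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\textit{Step 1: strong convergence.} Let $\nu_{t,r}$ be the Young measure of \S\ref{sec:noloss}. For $|\xi|<k^2$, the fields $(\eta_\xi(U^j),c^jq_\xi(U^j))$ are locally equi-integrable, and $|c^jq_\xi|\leq\eta_\xi$. By \eqref{eq:source} and Lemma \ref{lemma:interaction}, $\Sigma_\xi$ is bounded in $L^1_{loc}(\R_+^2)$. By \eqref{eq:entropyineq},
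$$\partial_t\eta_\xi+\partial_r(cq_\xi)-\Sigma_\xi$$
is a non-negative measure, and testing with a cut-off bounds its mass locally.

For small $\xi_1,\xi_2$, the exponents of $\Phi_{\xi_1}\Phi_{\xi_2}$ are close to $(2/(1+k^2),0)\in\Pi$. By \eqref{eq:Pi} and \eqref{eq:interaction}, the expression \eqref{eq:commutator} is then bounded in $L^p_{loc}$ for some $p>1$. So Lemma \ref{lemma:divcurl} applies and gives \eqref{eq:Tartar} almost everywhere.

The other hypotheses of Lemma \ref{lemma:reduction} follow from Lemmas \ref{lemma:interaction} and \ref{lemma:noloss}. Hence, along a subsequence, $U^j\to U$ almost everywhere, with $U\in K\cup\{0\}$. By Lemma \ref{lemma:noloss},
$$\int_0^T\!\!\int E\,dr\,dt=MT=\lim_{j\to\infty}\int_0^T\!\!\int E^j\,dr\,dt.$$
Scheff\'e's lemma gives $E^j\to E$ in $L^1((0,T)\times\R_+)$. The same convergence follows for $S^j$, $P^j$, $\rho^j$ and $[\rho^j]_j$, which are dominated by $E^j$.

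Along a further subsequence, $U^j(t)\to U(t)$ in $L^1(\R_+)$ for almost every $t$. Thus $\int E\,dr=M$. By \eqref{eq:metricbounds}, the functions $m^j,D^j,h^j$ converge almost everywhere to those given by \eqref{eq:metric}. The bounds \eqref{eq:metricbounds}, \eqref{eq:lapse} and those of Lemmas \ref{lemma:origin} and \ref{lemma:interaction} pass to the limit by Fatou's lemma. This proves the estimates in the theorem.

To complete the proof of Definition \ref{def:solution}(i) for $\ka=1$, note that $2E/D\leq1/D-r(\log D)_r$. Integrating by parts and using $\log D\leq0$, we get
$$2\int_0^1\frac ED\,dr\leq\int_0^1\frac{dr}D-\log D(t,1)\leq\frac2{d_0}+2t.$$

\textit{Step 2: the quadratic term.} Let $\ka=1$. We claim that
\begin{equation}\label{eq:L2}
(\rho^j)^2\to\rho^2\qquad\text{in }L^1_{loc}([0,\infty)\times\R_+).
\end{equation}
Fix $0\leq\chi\in C_c^\infty([0,\infty)\times\R_+)$ and $\xi\in(0,k^2)$. From \eqref{eq:entropyineq} for $\xi$, subtract the corresponding equality for $k^2$, and take $\varphi=\chi(M+1-m^j)\geq0$. By \eqref{eq:wedge}, the terms in which $m^j$ is differentiated give
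$$\chi c\rho\big(k^2\rho-Z_\xi^-+Z_\xi^+\big)\geq\chi c\rho\big(k^2\rho-Z_\xi^-\big).$$
The first term of \eqref{eq:source} contributes to $\Sigma_\xi-\Sigma_{k^2}$ the amount
$$\frac hr[\rho]_j\big((1-b)Z_\xi^+-(1+b)Z_\xi^-+2k^2\rho\big)\geq-\frac2r\rho\big(Z_\xi^--k^2\rho\big)_+.$$
It follows that, with $C$ independent of $j$ and $\xi$,
\begin{equation}\label{eq:defect}
\iint\chi c^j\big(k^2\rho^2-\rho Z_\xi^-\big)(U^j)\leq C\iint_{\supp\chi}X_\xi(U^j)+C\int\chi(0,r)|\eta_\xi-\eta_{k^2}|(U_0^j)\,dr,
\end{equation}
where
$$X_\xi=\rho(Z_\xi^--k^2\rho)_++|\eta_\xi-\eta_{k^2}|+|q_\xi-q_{k^2}|+(1-A)|q_\xi|+Z_\xi^++|Z_\xi^--k^2\rho|.$$
The function $X_\xi$ is continuous on $\overline K$ and bounded by $\rho Z_\xi^-+C(1+E)$. By Step 1 and the equi-integrability in Lemma \ref{lemma:interaction}, every term of \eqref{eq:defect}, except possibly the one with $k^2\rho^2$, converges to its value at $U$ or $U_0$ as $j\to\infty$.

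Now let $\xi\uparrow k^2$. On $K\cup\{0\}$ we have $X_\xi\to0$ and $\rho Z_\xi^-\to k^2\rho^2$ pointwise. To find a dominating function, observe that the first identity in \eqref{eq:exponents} gives $A\leq b+(1-b)A(0)$. So, for $\rho\geq1$,
$$\rho Z_\xi^-\leq(\rho^2)^b\big(\rho^{1+A(0)}e^{-u}\big)^{1-b}\leq C(\rho^2+\rho Z_0^-).$$
For $\rho\leq1$ we have $\rho Z_\xi^-\leq CE$. Both bounds are locally integrable, and dominated convergence yields
$$\limsup_{j\to\infty}\iint\chi c^j(\rho^j)^2\leq\iint\chi c\rho^2.$$
Fatou's and Scheff\'e's lemmas, with the local lower bound on $c^j$, now give \eqref{eq:L2}.

\textit{Step 3: the Euler equations.} The densities and fluxes in \eqref{eq:approx} converge in $L^1((0,T)\times\R_+)$, which gives \eqref{eq:weakE}. By Steps 1 and 2, $\zeta_jf^j\rho^j\to f\rho$ in $L^1_{loc}([0,\infty)\times\R_+)$. If $\varphi(t,0)=0$, then $|\varphi|\leq Cr$, and Lemma \ref{lemma:origin} gives
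$$\int_0^T\!\!\int_0^\la\big(|\zeta_jf^j\rho^j|+|f\rho|\big)|\varphi|\,dr\,dt\leq C\la$$
uniformly in $j$. This proves \eqref{eq:weakS}.

\textit{Step 4: the Einstein equations.} Let $\ka=1$. The equation $m_t=-cS$ passes to the limit directly. Where $\zeta_j=1$, the approximate solution satisfies $(rD)_t=2cS$ and $(rD)_r=1-2E$. Since $(rD)^{-1}\in W^{1,p}_{loc}$ for all $p<\infty$, we may multiply the momentum equation by it. Using $EP-S^2=k^2\rho^2$, we obtain
$$\Big(\frac S{rD}\Big)_t+\Big(\frac{hP}r\Big)_r=\frac{f\rho}{rD}+\frac{h(2k^2\rho^2-P)}{r^2D}.$$
By \eqref{eq:L2}, this identity also holds for $U$. For $U$, its right side equals
$$\frac h{r^2D}\Big(2k^2D\rho-(E-P)\frac mr-P\Big).$$
On the other hand, \eqref{eq:metric} gives
$$\Big(\frac{hm}{r^2}\Big)_r+\frac{c_r}r=\frac h{r^2D}\Big((E+P)\frac mr+PD\Big).$$
Adding the two identities proves the second equation in \eqref{eq:remaining}.

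\textit{Step 5: the entropy inequality.} Let $\beta=(n-1)k^2/(1+k^2)>0$ and $Y=r^\beta D^{-1/2}$. Up to a positive constant, $(Y\eta_0,Yq_0)=\mathcal S(\cosh u,\sinh u)$. We have $A(0)=(1+k^2)^{-1}$ and $Z_0^+-Z_0^-=k^2q_0$. For the approximate solution, where $\zeta_j=1$, \eqref{eq:source} and \eqref{eq:wedge} give
\begin{align*}
\Sigma_0&=\frac{q_0}r\Big(\ka k^2h[\rho]_j+\ka\frac{hm}r-\beta c\Big),\\
\eta_0(\log Y)_t+cq_0(\log Y)_r&=\frac{q_0}r\Big(-\ka k^2h\rho-\ka\frac{hm}r+\beta c\Big).
\end{align*}
Testing \eqref{eq:entropyineq} with $Y\varphi$ therefore yields the weak form, including the initial term, of
$$(Y\eta_0)_t+(cYq_0)_r\geq\ka k^2\frac hr\big([\rho]_j-\rho\big)Yq_0.$$
The right side tends to zero almost everywhere and is locally equi-integrable by Lemma \ref{lemma:interaction}. This proves \eqref{eq:secondlaw} for $\varphi$ supported in $r>0$.

For general $\varphi$, we apply this to $\varphi\,\theta(r/\la)$, with $\theta$ as in \S\ref{sec:noloss}. Since $cY|q_0|\leq Cr^\beta h(1+E)$, the term containing $\theta'$ is at most
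$$C\la^{\beta-1}\int_0^T\!\!\int_\la^{2\la}h(1+E)\,dr\,dt\leq C\la^\beta.$$
Here we used \eqref{eq:lapse} if $\ka=1$, and the flux bound of Lemma \ref{lemma:origin} if $\ka=0$. The other terms converge as $\la\to0$, because $(1+E)/D$ is integrable near the origin. This proves \eqref{eq:secondlaw} and completes the proof of Theorem \ref{thm:main}.\qed

\appendix
\section{}

\textit{The entropy identities.} Write $\mathsf c=\cosh u$, $\mathsf s=\sinh u$, $a=(1+k^2)A$ and $\tau=\xi/k^2$, and drop the subscript $\xi$. From the definitions, $a=1+\xi b$ and $a\tau=b+\xi$. For smooth $U$ with values in $K$, set
$$\mathcal U=\mathsf c\,\partial_t+\mathsf s\,\partial_r,\qquad\mathcal X=\mathsf s\,\partial_t+\mathsf c\,\partial_r,\qquad(R_0,R_1)=U_t+F(U)_r.$$
Differentiation gives
\begin{gather*}
\mathsf cR_0-\mathsf sR_1=(1+k^2)\rho(\mathcal U\ell+\mathcal Xu),\qquad\mathsf cR_1-\mathsf sR_0=(1+k^2)\rho(\mathcal Uu+k^2\mathcal X\ell),\\
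\eta_t+q_r=a\Phi\big((\mathcal U\ell+\mathcal Xu)+\tau(\mathcal Uu+k^2\mathcal X\ell)\big).
\end{gather*}
Hence $(\eta,q)$ is an entropy pair, and
$$\nabla\eta=A\rho^{-1}\Phi\,(\mathsf c-\tau\mathsf s,\ \tau\mathsf c-\mathsf s).$$
Since $F$ and $q$ are homogeneous of degrees $1$ and $A$, we have $\nabla\eta\cdot F=\nabla q\cdot U=Aq$. The rest of \eqref{eq:gradient}, and \eqref{eq:wedge}, follow by substitution from
$$Z^--Z^+=\Phi(\xi\mathsf c-k^2\mathsf s),\qquad Z^-+Z^+=\Phi(k^2\mathsf c-\xi\mathsf s).$$
The same formulae show that
\begin{equation}\label{eq:cancel}
(1-k^2)(1-A)q+2A(Z^--Z^+)=\Phi\big((\xi+k^2b)\mathsf c-(k^2+\xi b)\mathsf s\big)=(1+b)Z^--(1-b)Z^+.
\end{equation}

For the Hessian, we have $U_r=(1+k^2)\ell_rU+u_r\partial_uU$, with $\partial_uU=(1+k^2)\rho(2\mathsf{sc},\mathsf c^2+\mathsf s^2)$. Homogeneity gives
$$\nabla^2\eta(U,U)=A(A-1)\eta,\qquad\nabla^2\eta(U,\partial_uU)=(A-1)a\Phi(\mathsf s+\tau\mathsf c).$$
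Differentiating $\nabla\eta$ in $u$ gives
$$\nabla^2\eta(\partial_uU,\partial_uU)=a\Phi\big((b\tau-1)\mathsf c+(b-\tau)\mathsf s\big)=A(A-1)(1+k^2)^2k^{-2}\eta.$$
Therefore
$$\nabla^2\eta(U_r,U_r)=A(A-1)\frac{(1+k^2)^2}{k^2}\Phi\big((\mathsf c+\xi\mathsf s)(k^2\ell_r^2+u_r^2)+2(k^2\mathsf s+\xi\mathsf c)\ell_ru_r\big),$$
which is \eqref{eq:hessian}.

\textit{The angular Einstein equation.} For a metric $-N^2dt^2+L^2dr^2+r^2d\Omega^2$ in $3+1$ dimensions, this equation has the divergence form
$$-\Big(\frac{L_t}N\Big)_t+\Big(\frac{N_r}L\Big)_r+\frac1r\Big(\frac NL\Big)_r=8\pi NLp.$$
In our case $N=h\sqrt D$ and $L=1/\sqrt D$. By \eqref{eq:metric} and $m_t=-cS$,
$$\frac{L_t}N=-\frac S{rD},\qquad\frac{N_r}L=\frac{hP}r+\frac{hm}{r^2},\qquad\frac NL=c,\qquad8\pi NLp=\frac{2k^2h\rho}{r^2}.$$
This gives the second equation in \eqref{eq:remaining}.

\textit{Test functions at the origin.} Let $\ka=0$ and $\mathbf x=r\mathbf y$ with $|\mathbf y|=1$. The spatial stress is
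$$\frac{(P-k^2\rho)\,\mathbf y\otimes\mathbf y+k^2\rho\,\mathrm{Id}}{|\mathbb S^{n-1}|r^{n-1}}.$$
Given a vector test function $\boldsymbol\phi$ on $[0,\infty)\times\R^n$, let $\varphi(t,r)$ be the mean of $\mathbf y\cdot\boldsymbol\phi(t,r\mathbf y)$ over the unit sphere. Then $\varphi(t,0)=0$, but $\varphi_r(t,0)$ need not vanish. As in \cite[Appendix]{Sch}, the means of $(\mathbf y\otimes\mathbf y):\nabla\boldsymbol\phi$ and $\operatorname{div}\boldsymbol\phi$ are $\varphi_r$ and $\varphi_r+(n-1)\varphi/r$. So the momentum equation on $\R^n$, tested with $\boldsymbol\phi$, is exactly \eqref{eq:weakS}. The energy equation reduces to \eqref{eq:weakE} by taking the spherical mean of a scalar test function.

\end{document}
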